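\documentclass[a4paper,leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cstar}{\ensuremath{\mathrm{C}^*}}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\SU}{\mathrm{SU}}
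\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\textbf{\LARGE Classifying reduced C*-algebras of hyperbolic groups with a cyclic hierarchy via K-theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1em}
\noindent
\textbf{Abstract}.
We prove that K-theory is a complete isomorphism invariant for the reduced \Cstar-algebras of hyperbolic groups built from the trivial group by amalgamated free products and HNN extensions over cyclic subgroups. This class contains the free groups of finite rank, the hyperbolic surface groups and all hyperbolic limit groups. The proof is a d\'evissage in which edge groups are moved by flows generated by exponentially decaying $\ell^2$-cocycles. As an application, no non-cyclic group in the class is \Cstar-superrigid. In particular, infinitely many torsion-free hyperbolic groups have the same reduced \Cstar-algebra as the free group on two generators.

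\section{Introduction}

It is usually hard to decide whether two discrete groups have isomorphic reduced \Cstar-algebras. The classical way to tell them apart is K-theory, which allowed Pimsner and Voiculescu to recover $n$ from $\Cr(\FF_n)$ \cite{PV}. A group is called \emph{\Cstar-superrigid} if it is isomorphic to every group with the same reduced \Cstar-algebra. Torsion-free abelian groups \cite{Sch}, finitely generated torsion-free 2-step nilpotent groups \cite{ER} and certain amalgamated free products \cite{CI} have this property, and for a long time no torsion-free group was known to lack it. Free groups and surface groups are the natural non-amenable test cases.

Several isomorphism theorems have recently changed the picture. For von Neumann algebras, Shlyakhtenko showed that orientable hyperbolic surface groups generate free group factors \cite{Sh1}, and a preprint of OpenAI shows that all free group factors are isomorphic \cite{OAI}. For \Cstar-algebras, Hirshberg and Phillips proved an isomorphism theorem for infinite reduced free products \cite{HP}, and Elliott, Li and Niu obtained classification results for reduced free products of nuclear \Cstar-algebras \cite{ELN}. Adapting \cite{HP}, Curda, Hua and Slutsky found the first torsion-free groups that are not \Cstar-superrigid \cite{CHS}. Their examples are built from infinite free products and include $\FF_\infty$. These \Cstar-algebraic results concern algebras that are presented as free products, and a one-ended group supplies no such presentation. To our knowledge, it has remained open whether a free group of finite rank or a surface group is determined by its reduced \Cstar-algebra among finitely generated groups.

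We answer this question by solving the isomorphism problem in a class containing both kinds of groups. A group has a \emph{cyclic hierarchy} if it is obtained from copies of the trivial group by finitely many amalgamated free products and HNN extensions over trivial or infinite cyclic subgroups. Such groups are finitely presented and torsion-free. Denote by $\cH$ the class of hyperbolic groups with a cyclic hierarchy. It contains all hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups, in particular the hyperbolic surface groups. It also contains all hyperbolic limit groups \cite[Section 4]{Sela}.

\begin{introtheorem}[Corollary \ref{cor:k-theory} and Theorem \ref{thm:classification}]
\label{thm:A}
For $G, G' \in \cH$ the following statements are equivalent.
\begin{itemize}
\item $\Cr(G) \cong \Cr(G')$.
\item $\rK_i(\Cr(G)) \cong \rK_i(\Cr(G'))$ for $i = 0,1$.
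\item $\rH_i(G,\ZZ) \cong \rH_i(G',\ZZ)$ for $i = 1,2$.
\end{itemize}
Moreover, $\rK_0(\Cr(G)) \cong \ZZ \oplus \rH_2(G,\ZZ)$ and $\rK_1(\Cr(G)) \cong \rH_1(G,\ZZ)$.
\end{introtheorem}

Our use of K-theory follows the work of Raum and Skalski on right-angled Hecke \Cstar-algebras \cite{RS}. They cut an algebra into amalgamated free products and glue KK-equivalences of the pieces. By induction they reach a model whose K-theory, with explicit generators, is computed from the exact sequences of Fima and Germain \cite{FG}. We run a similar d\'evissage with isomorphisms in place of KK-equivalences. After taking a free product with a fixed acyclic group $P$, each step replaces a relation $r = 1$ by a relation that matters only through the homology class of $r$. The resulting models are classified by the Smith normal form, and an absorption theorem removes $P$.

The isomorphisms to be glued come from a derivation introduced in \cite{OAI}. There it is integrated for finitely supported cocycles on free groups, in the spirit of \cite{Voi}, and moves a long word approximately to a prescribed position. Gluing requires moving a given edge group exactly, and finitely supported cocycles do not suffice for this. Two new ingredients close the gap. First, the derivation generates a flow of \Cstar-automorphisms for every exponentially decaying $\ell^2$-cocycle on every finitely generated group. Second, groups in $\cH$ have a spectral gap which provides such cocycles with prescribed values. Our absorption theorem follows the perturbation scheme of \cite{OAI}; see \cite{Sh2,ELN} for related results on semicircular systems. Absorption of acyclic free factors appears in \cite{CHS}, and identifying an amalgam by changing the position of its edge algebra is the strategy of \cite{Sh1}.

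Our second result describes the range of the invariant and shows how much of the group is lost.

\begin{introtheorem}[Theorem \ref{thm:range}]
\label{thm:B}
The pairs $(\rK_0, \rK_1)$ arising from non-cyclic groups in $\cH$ are exactly the pairs $(\ZZ^{1+h}, \ZZ^{n+h} \oplus T)$ with $h \geq 0$, $n \geq 2$ and $T$ finite abelian. Every non-cyclic group in $\cH$ has the same reduced \Cstar-algebra as infinitely many pairwise non-isomorphic groups in $\cH$. In particular, it is not \Cstar-superrigid.
\end{introtheorem}

For instance, if $\Sigma_g$ is the closed orientable surface of genus $g \geq 3$, then
\begin{gather*}
\Cr(\FF_2) \cong \Cr(\langle a,b,c \mid a^2b^2c^3 \rangle)
\qquad \text{and} \qquad
\Cr(\pi_1\Sigma_g) \cong \Cr(\pi_1\Sigma_2 * \FF_{2g-4}).
\end{gather*}
So the reduced \Cstar-algebra of a torsion-free hyperbolic group determines neither the minimal number of generators nor the number of ends.

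\subsection*{Organisation of the article}

Section \ref{sec:prelim} collects background on amalgams, unitary groups and cyclic hierarchies. The flows are constructed in Section \ref{sec:flows} and the cocycles in Section \ref{sec:cocycles}. Section \ref{sec:absorption} proves the absorption theorem. In Section \ref{sec:models} we pass to the models and compute their K-theory. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:classification}.

\section{Preliminaries}
\label{sec:prelim}

In this section we fix conventions, state the K-theoretic results we use, and describe the splittings that occur in $\cH$.

\begin{notation}
Every \Cstar-algebra is unital and carries a distinguished faithful tracial state $\tau$, the canonical one for $\Cr(G)$. Free products of \Cstar-algebras are reduced. Until Section \ref{sec:classification}, isomorphisms and automorphisms are understood to preserve traces. We use freely that the trace determines the norm, through $\|x\| = \lim_k \tau((x^*x)^k)^{1/2k}$. We regard $G \subset \Cr(G) \subset \mathrm{L}(G) \subset \ell^2(G)$, write $1$ for the neutral element, $\delta_1 \in \ell^2(G)$ for its point mass, and put $[g,h] = ghg^{-1}h^{-1}$.
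\end{notation}

\subsection{Amalgamated free products and HNN extensions}

Abbreviate $\rK_i(\Cr(G))$ to $\rK_i(G)$. For countable groups, an amalgam $G = H *_E K$ gives a six-term exact sequence
\begin{equation}
\label{eq:six-term}
\dotsb \to \rK_i(E) \to \rK_i(H) \oplus \rK_i(K) \to \rK_i(G) \to \rK_{1-i}(E) \to \dotsb,
\end{equation}
whose degree-preserving maps are induced, up to sign, by the inclusions \cite{Pim,FG}. For the free group on a finite set $X$, the group $\rK_0(\FF(X))$ is $\ZZ[1]$ and the classes $[x]$, $x \in X$, form a basis of $\rK_1(\FF(X))$ \cite{PV}.

The following gluing lemma plays the role that \cite[Proposition 3.1]{RS} plays for KK-equivalences.

\begin{lemma}
\label{lem:gluing}
Let $\theta: \Cr(H) \to \Cr(H')$ be an isomorphism, and let $u \in H$, $u' \in H'$ be elements of infinite order with $\theta(u) = u'$.
\begin{enumerate}
\item If $K$ is a group and $v \in K$ has infinite order, then $\theta$ and the identity of $K$ extend to an isomorphism $\Cr(H *_{u = v} K) \to \Cr(H' *_{u' = v} K)$.
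\item If $v \in H$ and $v' \in H'$ have infinite order and $\theta(v) = Wv'W^*$ for a unitary $W \in \Cr(H')$, then $\theta$ and $t \mapsto Wt$ extend to an isomorphism
\begin{gather*}
\Cr(\langle H,t \mid tut^{-1} = v \rangle) \to \Cr(\langle H',t \mid tu't^{-1} = v' \rangle).
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
For (ii), consider the universal *-algebra generated by $\Cr(H)$ and a unitary $t$ implementing the isomorphism $\Cstar(u) \to \Cstar(v)$. It maps with dense range into both algebras, and it suffices to show that the two induced traces agree. Using the conditional expectations onto $\Cstar(u)$ and $\Cstar(v)$, we see that it is spanned by $\Cr(H)$ and the reduced words $x_0t^{\eps_1}x_1 \dotsm t^{\eps_k}x_k$ with $k \geq 1$. Here reduced means that $x_j \perp \Cstar(u)$ if $(\eps_j,\eps_{j+1}) = (1,-1)$ and $x_j \perp \Cstar(v)$ if $(\eps_j,\eps_{j+1}) = (-1,1)$. Reduced words have trace zero by Britton's lemma. Their images in the second algebra are again reduced, because $x \perp \Cstar(u)$ implies $\theta(x) \perp \Cstar(u')$ and $x \perp \Cstar(v)$ implies $W^*\theta(x)W \perp \Cstar(v')$. This proves (ii). The proof of (i) is the same, with alternating products of elements orthogonal to the amalgamated subalgebra.
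\end{proof}

In a free product $\Cr(\Gamma) * B$ we write $b^{(k)} = kbk^{-1}$ for $b \in B$ and $k \in \Gamma$. The algebras $B^{(k)}$, $k \in \Gamma$, are free. We need a special case of the Khintchine inequality of Ricard and Xu \cite[Section 2]{RX}.

\begin{lemma}
\label{lem:khintchine}
Let $b_1, \dotsc, b_m \in B$ be contractions of trace zero, and let $c$ be a finitely supported function on the tuples $(k_1, \dotsc, k_m) \in \Gamma^m$ with $k_j \neq k_{j+1}$. Then
\begin{gather*}
\Bigl\| \sum c(k_1, \dotsc, k_m)\, b_1^{(k_1)} \dotsm b_m^{(k_m)} \Bigr\| \leq (2m+1)\|c\|_2.
\end{gather*}
\end{lemma}
\begin{proof}
On the free product Hilbert space of the $B^{(k)}$, let $Q_k$ project onto the words starting in $B^{(k)}$. A letter $b \in B^{(k)}$ of trace zero is the sum of its creation part $Q_kbQ_k^\perp$, its diagonal part $Q_kbQ_k$ and its annihilation part $Q_k^\perp bQ_k$. When the product is expanded, only $2m+1$ patterns survive: creation parts, then at most one diagonal part, then annihilation parts. Each pattern contributes $\sum_{I,J} V_I y_{IJ} V_J'^*$, where $(V_I)$ and $(V'_J)$ are families of contractions with orthogonal ranges. Here $y_{IJ}$ is either the scalar $c(I,J)$ or a block diagonal operator of norm at most $\max_k |c(I,k,J)|$. So the contribution has norm at most $(\sum \|y_{IJ}\|^2)^{1/2} \leq \|c\|_2$.
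\end{proof}

\subsection{Unitaries of determinant one}

Denote by $\SU(A)$ the group generated by the unitaries $e^{iS}$ with $S = S^* \in A$ and $\tau(S) = 0$. It is normal in the unitary group and is respected by trace preserving *-homomorphisms. For unitaries $x,y \in A$ we write $x \equiv y$ if $xy^* \in \SU(A)$.

\begin{lemma}
\label{lem:su}
\begin{enumerate}
\item If $(x_t)_{t \in [0,1]}$ is a $\mathrm{C}^1$-path of unitaries with $\tau(\dot x_t x_t^*) = 0$ for all $t$, then $x_1 \equiv x_0$.
\item If $F$ is a free group, then $[F,F] \subset \SU(\Cr(F))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s$ near $t$ we have $\frac{d}{ds}\tau(\log(x_sx_t^*)) = \tau(\dot x_s x_s^*) = 0$. Hence $x_s \equiv x_t$, and (i) follows.

By normality, it suffices to prove (ii) for $c = [a,b] \in \FF(a,b)$. The algebra $\Cr(\FF_2)$ has stable rank one \cite{DHR}, so a unitary with trivial $\rK_1$-class is connected to $1$ \cite{Rie}. Thus $c = e^{iS_1} \dotsm e^{iS_l}$ with self-adjoint $S_j$. The de la Harpe--Skandalis determinant \cite{dlHS} is a homomorphism from the identity component of the stable unitary group to $\RR/\tau_*(\rK_0(\FF_2)) = \RR/\ZZ$, and it sends $c$ to $\frac{1}{2\pi}\sum_j \tau(S_j)$. This value is zero, because $\mathrm{diag}(c,1,1)$ is the commutator of $\mathrm{diag}(a,a^{-1},1)$ and $\mathrm{diag}(b,1,b^{-1})$, which lie in the identity component. Therefore $c = \prod_j e^{i(S_j - \tau(S_j))}$.
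\end{proof}

\subsection{Cyclic hierarchies}
\label{sec:hierarchies}

We use the following standard facts about a torsion-free hyperbolic group \cite[Chapter III.$\Gamma$]{BH}. Every non-trivial element lies in a unique maximal cyclic subgroup, and these subgroups are malnormal. Non-trivial elements of two different maximal cyclic subgroups have powers that freely generate a free group. We call a non-trivial element \emph{indivisible} if it generates a maximal cyclic subgroup.

\begin{lemma}
\label{lem:steps}
Every group in $\cH$ is obtained from copies of $1$ and $\ZZ$ by finitely many steps of the following types, in which $H,K \in \cH$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G = H * K$.
\item $G = H *_{u = v} K$, where $u \in H$ is indivisible and $1 \neq v \in K$.
\item $G = \langle H,t \mid tut^{-1} = v \rangle$, where $u \in H$ is indivisible and $v \in H$ is not conjugate in $H$ to an element of $\langle u \rangle$.
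\end{enumerate}
\end{lemma}
\begin{proof}
Vertex groups of a cyclic splitting of a hyperbolic group are quasiconvex \cite[Proposition 1.2]{Bow}, so all groups in the hierarchy lie in $\cH$. Splittings over the trivial group give steps of type (a). Consider a splitting over $\ZZ$, and suppose that $u = u_0^k$ and $v = v_0^l$ in the vertex groups, with $k,l \geq 2$. Then $v_0$ and $u_0$, respectively $v_0$ and $tu_0t^{-1}$, lie in one maximal cyclic subgroup of $G$. But they do not commute, by the normal form theorem. By symmetry we may thus assume that $u$ is indivisible. Finally, suppose that $v = gu^kg^{-1}$ with $g \in H$ in the HNN case. By malnormality, $g^{-1}t$ lies in the maximal cyclic subgroup of $G$ containing $u$. This is impossible, since the exponent sum of $t$ is $1$ on $g^{-1}t$ and $0$ on $u$.
\end{proof}

A step of type (b) with $H$ cyclic returns $K$, and a step of type (c) with $H$ cyclic cannot occur. So the only non-cyclic group obtained in one step from cyclic groups is $\ZZ * \ZZ$.

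The construction yields a finite presentation $G = \langle X \mid R \rangle$, which we call \emph{hierarchical}. In case (a) take the union of the presentations of $H$ and $K$. In case (b) add to this union the relator $vu^{-1}$. In case (c) add to the presentation of $H$ the generator $t$ and the relator $t^{-1}vtu^{-1}$. By induction the presentation complex is homotopy equivalent to a graph of aspherical spaces with $\pi_1$-injective attaching maps, so it is aspherical. Hence $\rH_1(G,\ZZ)$ and $\rH_2(G,\ZZ)$ are the cokernel and the kernel of the map $\ZZ^R \to \ZZ^X$ given by the abelianised relators. The number
\begin{gather*}
n(G) = |X| - |R| = \operatorname{rank} \rH_1(G,\ZZ) - \operatorname{rank} \rH_2(G,\ZZ)
\end{gather*}
equals $n(H) + n(K)$, $n(H) + n(K) - 1$ and $n(H)$ in the three cases. As $n(1) = 0$ and $n(\ZZ) = 1$, induction gives $n(G) \geq 2$ for every non-cyclic $G \in \cH$.

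For $w \in \FF(X)$ let $\partial w \in (\ZZ G)^X$ be the row of Fox derivatives, and let $J$ be the matrix with rows $\partial r$, $r \in R$. A \emph{cocycle} with values in a left module $V$ is a map $D: G \to V$ with $D(gh) = D(g) + gD(h)$. Cocycles correspond to columns $\zeta \in V^X$ with $J\zeta = 0$, through $D(w) = \partial w \cdot \zeta$. For a right module $V$, asphericity shows that $\rH_*(G,V)$ is the homology of
\begin{equation}
\label{eq:complex}
0 \to V^R \xrightarrow{\ \cdot J\ } V^X \to V \to 0,
\end{equation}
where the map $V^X \to V$ sends $\xi\,\partial w$ to $\xi(w-1)$.

\section{Exponentially decaying cocycles generate flows}
\label{sec:flows}

In this section we integrate the derivation of \cite[Section 3]{OAI} for cocycles of infinite support. The vector field is then not polynomial, and the Picard iteration used there is not available. We construct analytic vectors instead, using a scale of norms as in Ovsyannikov's proof of the Cauchy--Kovalevskaya theorem.

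\begin{notation}
For a finitely generated group $\Gamma$ with word length $|\cdot|$, let $\cE(\Gamma)$ be the space of real functions $\xi$ on $\Gamma$ such that $e^{\rho|\cdot|}\xi \in \ell^2(\Gamma)$ for some $\rho > 0$. It is translation invariant and independent of the generating set, and $\cE(\Gamma) \subset \cE(\Gamma')$ if $\Gamma \leq \Gamma'$. A cocycle with values in $\cE(\Gamma)$ is called \emph{tame}. If $\Gamma$ is an increasing union of finitely generated groups $\Gamma_k$, we call a cocycle tame if it maps each $\Gamma_k$ into $\cE(\Gamma_k)$.

Given $S = S^* \in B$ with $\tau(S) = 0$ and $\xi \in \ell^2(\Gamma,\RR)$, put $s(\xi) = \sum_k \xi(k)S^{(k)} \in \Cr(\Gamma) * B$. By Lemma \ref{lem:khintchine}, the sum converges and $\|s(\xi)\| \leq 3\|S\|\|\xi\|_2$.
\end{notation}

\begin{theorem}
\label{thm:flow}
Let $D$ be a tame cocycle on $\Gamma$, and let $S = S^* \in B$ have trace zero. There is a point-norm continuous one-parameter group $(\alpha_t)$ of automorphisms of $A = \Cr(\Gamma) * B$ that fixes $B$ pointwise and satisfies
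\begin{gather*}
\frac{d}{dt}\alpha_t(g) = \alpha_t\bigl(i\,s(D(g))\,g\bigr) \qquad (g \in \Gamma).
\end{gather*}
\end{theorem}
\begin{proof}
We may assume $\|S\| \leq 1$. Until the last paragraph, $\Gamma$ is finitely generated. We fix a finite symmetric generating set and write $d(k,l) = |k^{-1}l|$.

\emph{Step 1: the derivation.}
The *-algebra $A_0$ generated by $\Gamma$ and $B$ is their algebraic free product. By the cocycle identity there is a *-derivation $\cL: A_0 \to A$ with $\cL|_B = 0$ and $\cL(g) = i\,s(D(g))g$. The algebra $A_0$ is spanned by the \emph{reduced words}
\begin{gather*}
x = b_1^{(k_1)} \dotsm b_m^{(k_m)}g, \qquad m \geq 0, \quad \tau(b_j) = 0, \quad k_j \neq k_{j+1} \ (1 \leq j < m).
\end{gather*}
All of these except $1$ have trace zero. Put $k_0 = 1$, $k_{m+1} = g$ and $\Delta_j = D(k_{j+1}) - D(k_j)$. Since $\cL(b^{(k)}) = i[s(D(k)),b^{(k)}]$, where the bracket is the additive commutator, we have
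\begin{gather*}
-i\cL(x) = \sum_{j=0}^m b_1^{(k_1)} \dotsm b_j^{(k_j)}\, s(\Delta_j)\, b_{j+1}^{(k_{j+1})} \dotsm b_m^{(k_m)}g.
\end{gather*}
Writing $b^\circ = b - \tau(b)$, the right-hand side is the sum of the following terms.
\begin{enumerate}[label=(\Roman*)]
\item For $0 \leq j \leq m$ and each $k$ different from the indices of the adjacent letters, insert $S^{(k)}$ after the first $j$ letters, with coefficient $\Delta_j(k)$.
\item For $1 \leq j \leq m$, replace $b_j$ by $(b_jS)^\circ$ with coefficient $\Delta_j(k_j)$, or by $(Sb_j)^\circ$ with coefficient $\Delta_{j-1}(k_j)$.
\item For $1 \leq j \leq m$, delete the $j$-th letter, with coefficient $\tau(b_jS)\bigl(D(k_{j+1}) - D(k_{j-1})\bigr)(k_j)$.
\end{enumerate}
The coefficient in (III) vanishes if $k_{j-1} = k_{j+1}$. Hence no further cancellation occurs: every term is a reduced word, and none of them is the word $1$. It follows that $\tau \circ \cL = 0$, so $\tau(\cL(x)y) = -\tau(x\cL(y))$ on $A_0$. In particular $\cL$ is closable in norm. From now on $\cL$ denotes the closure, which is again a *-derivation with $\tau \circ \cL = 0$.

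\emph{Step 2: the main estimate.}
A \emph{packet} is a sum of reduced words
\begin{gather*}
x = \sum c(k_1, \dotsc, k_m)\, b_1^{(k_1)} \dotsm b_m^{(k_m)}g
\end{gather*}
in which $m$, $g$, the contractions $b_j$ and the distances $d_j = d(k_j,k_{j+1})$, $0 \leq j \leq m$, are fixed. Such a sum is finite. Its \emph{size} is $n = m + \sum_j d_j$ and its \emph{mass} is $\mu = \|c\|_2$. Lemma \ref{lem:khintchine} gives $\|x\| \leq (2n+1)\mu$.

Let $\gamma_l$ be the maximum over all generators $a$ of the $\ell^2$-norm of $D(a)$ on the sphere of radius $l$. Choose $\rho > 0$ with $\sum_l (2l+1)^2e^{4\rho l}\gamma_l < \infty$. We claim that there is a constant $C$ with the following property. For every packet $x$ of size $n$ and mass $\mu$, the element $\cL(x)$ is a sum of packets whose sizes $n_\nu$ and masses $\mu_\nu$ satisfy
\begin{equation}
\label{eq:packet}
\sum_\nu e^{rn_\nu}\mu_\nu \leq Cne^{rn}\mu \qquad (\rho \leq r \leq 2\rho).
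\end{equation}

For the terms (I), choose for each pair $(k_j,k_{j+1})$ a geodesic $k_j = h_0, h_1, \dotsc, h_{d_j} = k_{j+1}$. Then $\Delta_j = \sum_{p < d_j} h_pD(h_p^{-1}h_{p+1})$. Fix $j$, $p$ and $l$, and consider the contribution of the $p$-th summand at the points $k$ with $d(h_p,k) = l$. Its coefficient function on $(m+1)$-tuples has norm at most $\gamma_l\mu$. The two new distances differ from $p$ and $d_j - p$ by at most $l$. So this contribution splits into at most $(2l+1)^2$ packets of size at most $n + 1 + 2l$. There are at most $n$ pairs $(j,p)$, and summing over $l$ gives a bound of the required form.

For the other terms we use $\|D(k) - D(k')\|_2 \leq C_0d(k,k')$, where $C_0 = \max_a \|D(a)\|_2$. For each $j$, the terms (II) form two packets of size $n$ and total mass at most $2C_0(d_{j-1} + d_j)\mu$. In (III), the vector $D(k_{j+1}) - D(k_{j-1})$ does not depend on $k_j$. By the Cauchy--Schwarz inequality in the variable $k_j$, the new coefficient function has norm at most $C_0(d_{j-1} + d_j)\mu$. Splitting it according to the value of $d(k_{j-1},k_{j+1}) \leq d_{j-1} + d_j$ gives packets of pairwise different sizes less than $n$. Their weights $e^{rn_\nu}$ add up to at most $e^{rn}/(e^\rho - 1)$. Since $\sum_j (d_{j-1} + d_j) \leq 2n$, this proves \eqref{eq:packet}.

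\emph{Step 3: exponentiation.}
For $r \in [\rho,2\rho]$ and $x \in A$, let $\|x\|_{(r)} \in [0,\infty]$ be the infimum of $\sum_\nu e^{rn_\nu}\mu_\nu$ over all representations of $x$ as a series of packets. This is finite on $A_0$, and $\|x\| \leq C'\|x\|_{(\rho)}$ for a constant $C'$. Let $\rho \leq r' < r \leq 2\rho$ and $\|x\|_{(r)} < \infty$. Because $\cL$ is closed and $ne^{-(r-r')n} \leq (r-r')^{-1}$, estimate \eqref{eq:packet} shows that $x$ is in the domain of $\cL$ and that
\begin{gather*}
\|\cL(x)\|_{(r')} \leq \frac{C}{r - r'}\|x\|_{(r)}.
\end{gather*}
Going from $2\rho$ to $\rho$ in $N$ equal steps, we obtain $\|\cL^N(x)\| \leq C'(CN/\rho)^N\|x\|_{(2\rho)}$. Thus
\begin{gather*}
\alpha_t(x) = \sum_{N \geq 0} \frac{t^N}{N!}\cL^N(x)
\end{gather*}
converges absolutely for all $x \in A_0$ and $|t| < t_0 = \rho/(eC)$. By the Leibniz rule $\alpha_t$ is a *-homomorphism. It preserves the trace, so it extends isometrically to $A$.

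On $\mathrm{L}^2(A)$ the operator $\cL$ is skew-symmetric and has the dense space $A_0$ of analytic vectors. By Nelson's theorem \cite{Nel}, its closure generates a unitary group $(V_t)$, which is given on $A_0$ by the series above when $|t| < t_0$. By continuity, $V_t|_A = \alpha_t$ for these $t$. The group law now shows that every $V_t$ restricts to an automorphism $\alpha_t$ of $A$. Continuity and the differential equation hold at $t = 0$ by the series, and hence everywhere.

Finally, let $\Gamma = \bigcup_k \Gamma_k$. The closed derivation for $\Gamma_{k+1}$ extends the one for $\Gamma_k$. So the corresponding flows agree on $\Cr(\Gamma_k) * B$ for small $t$, and hence for all $t$. Together they define a flow on $A$.
\end{proof}

We will use the flows in the following form. The estimates in (ii) are those of \cite[Proposition 3.1]{OAI}.

\begin{corollary}
\label{cor:moving}
For $y \in \SU(B)$ there is a constant $c_y$ with the following property. For every tame cocycle $D$ on $\Gamma$ there is an automorphism $\alpha$ of $\Cr(\Gamma) * B$ that fixes $B$ pointwise and satisfies, for all $g \in \Gamma$,
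\begin{enumerate}
\item $\alpha(g) \equiv g$;
\item $\|\alpha(g) - g\| \leq c_y\|D(g)\|_2$ and $\|\alpha(g) - yg\| \leq c_y\|D(g) - \delta_1\|_2$;
\item if $D(g) \in (1-g)\ell^2(\Gamma,\RR)$, then $\alpha(g) = WgW^*$ for a unitary $W \equiv 1$.
\end{enumerate}
\end{corollary}
\begin{proof}
First let $y = e^{iS}$ with $\tau(S) = 0$, and take $\alpha = \alpha_1$ and $c_y = 3\|S\|$. Statement (i) follows from Lemma \ref{lem:su}(i). For (ii), integrate the derivative of $\alpha_t(g)$ and
\begin{gather*}
\frac{d}{dt}\bigl(e^{-itS}\alpha_t(g)\bigr) = e^{-itS}\alpha_t\bigl(i\,s(D(g) - \delta_1)g\bigr).
\end{gather*}
If $D(g) = (1-g)\eta$, then $s(D(g))g = s(\eta)g - gs(\eta)$. Let $W_t$ be the unitary solution of $\dot W_t = i\alpha_t(s(\eta))W_t$ with $W_0 = 1$. Then $W_t^*\alpha_t(g)W_t$ is constant, and $W_1 \equiv 1$ by Lemma \ref{lem:su}(i).

For $y = e^{iS_1} \dotsm e^{iS_l}$, apply the automorphisms for $S_1, \dotsc, S_l$ in this order and take $c_y = 3\sum_j \|S_j\|$. All three statements pass to the composition, because each automorphism is isometric, fixes $B$ and respects $\equiv$.
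\end{proof}

\section{Constructing cocycles by d\'evissage}
\label{sec:cocycles}

In this section we find tame cocycles with prescribed values on groups in $\cH$. They come from a spectral gap, which we deduce from a statement about group homology. A unitary representation $\pi$ of $G$ is \emph{tempered} if it extends to $\Cr(G)$. This property passes to restrictions to subgroups. We write $\pi$ also for the underlying space, regarded as a right module through $\xi g = g^{-1}\xi$ when necessary, and $\pi^g$ for the space of $g$-invariant vectors. Homology is ordinary, unreduced group homology. In particular $\rH_1(\langle g \rangle,\pi) = \pi^g$ if $g$ has infinite order.

\begin{lemma}
\label{lem:orthogonal}
In a tempered representation of a torsion-free hyperbolic group, vectors invariant under two different maximal cyclic subgroups are orthogonal.
\end{lemma}
\begin{proof}
Such vectors $\xi,\eta$ are invariant under elements $g,h$, respectively, that freely generate a free group. The elements $h^jg^j$, $j \geq 1$, also form a free family, so $\|\sum_{j=1}^N h^jg^j\| \leq 2\sqrt{N}$ in the reduced \Cstar-algebra \cite{Haa}. Since $\langle h^jg^j\xi,\eta \rangle = \langle \xi,\eta \rangle$ for all $j$, we get $N|\langle \xi,\eta \rangle| \leq 2\sqrt{N}\|\xi\|\|\eta\|$ for all $N$.
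\end{proof}

\begin{proposition}
\label{prop:homology}
Let $G \in \cH$ and let $\pi$ be tempered. Then $\rH_2(G,\pi) = 0$, and the natural map
\begin{gather*}
\Phi: \bigoplus_C \rH_1(C,\pi) \to \rH_1(G,\pi)
\end{gather*}
is injective. The sum is algebraic and runs over representatives of the conjugacy classes of maximal cyclic subgroups.
\end{proposition}
\begin{proof}
The statement does not depend on the representatives, and it is clear for cyclic groups. Assume that $G$ arises by a step of Lemma \ref{lem:steps} from vertex groups for which it holds. Let $E$ be the edge group, so $E = 1$ or $E = \langle u \rangle$. With coefficients in $\pi$ and with $G_o$ running over the one or two vertex groups, the Mayer--Vietoris sequence \cite[Section VII.9]{KBrown} and the induction hypothesis give an exact sequence
\begin{gather*}
0 \to \rH_2(G) \to \rH_1(E) \xrightarrow{\ \iota\ } \bigoplus_o \rH_1(G_o) \to \rH_1(G) \xrightarrow{\ \kappa\ } \rH_0(E).
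\end{gather*}
By induction, $V = \bigoplus_o \bigoplus_{C \leq G_o} \rH_1(C)$ is a subspace of $\bigoplus_o \rH_1(G_o)$.

In case (a) we have $\rH_1(E) = 0$, and we put $V' = V$. In cases (b) and (c), we choose $\langle u \rangle$ and the maximal cyclic subgroup containing $v$ among the representatives in their vertex groups. They index different summands of $V$. Let $V'$ be the sum of all summands except the one of $\langle u \rangle$. Then $\iota$ takes values in $V$, and its component in $\rH_1(\langle u \rangle)$ is the identity up to sign. In all cases we conclude that $\rH_2(G) = 0$ and that $V'$ injects into $\rH_1(G)$.

A maximal cyclic subgroup of $G$ that fixes a vertex of the Bass--Serre tree is conjugate to a group indexing a summand of $V'$. Indeed, if it is conjugate to $\langle u \rangle$, we can use $\langle v \rangle$ instead. So $\Phi$ is injective on the sum of these elliptic summands, and $\kappa\Phi$ vanishes on it. It remains to prove that $\kappa\Phi$ is injective on the sum of the other summands.

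Let $f$ be the oriented edge with stabiliser $E$. For a non-elliptic $C$, let $g_{C,1}f, \dotsc, g_{C,l}f$ be the edges in a fundamental segment of its axis. The map $\kappa$ is the connecting map for the augmented chain complex of the tree. It therefore sends the image of a finite family $(\xi_C)$ of $C$-invariant vectors to the class of
\begin{gather*}
\zeta = \sum_{C,j} \pm\, g_{C,j}^{-1}\xi_C,
\end{gather*}
where the signs record the orientations of the edges. For $z \in E$, the vector $zg_{C,j}^{-1}\xi_C$ is invariant under $zg_{C,j}^{-1}Cg_{C,j}z^{-1}$. These maximal cyclic subgroups are different for different triples $(C,j,z)$. To see this, note that an equality forces $C = C'$ and, by malnormality, $g_{C,j'}z'^{-1}zg_{C,j}^{-1} \in C$. This element takes $g_{C,j}f$ to $g_{C,j'}f$, so $j = j'$. It then fixes an edge, so it is trivial and $z = z'$.

Suppose that $(\xi_C) \neq 0$. By Lemma \ref{lem:orthogonal}, the vector $\zeta$ is non-zero and its $E$-translates are pairwise orthogonal. If $E = 1$, then $\rH_0(E) = \pi$ and we are done. Otherwise $\rH_0(E) = \pi/(1-u)\pi$. The sums $\sum_{k=0}^{N-1} u^k\zeta$ have norm $\sqrt{N}\|\zeta\|$, whereas they would be bounded if $\zeta \in (1-u)\pi$. So the class of $\zeta$ is non-zero.
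\end{proof}

\begin{proposition}
\label{prop:prescribed}
Let $G \in \cH$.
\begin{enumerate}
\item For every indivisible $u \in G$ and every $\xi \in \cE(G)$ there is a tame cocycle $D$ with $D(u) = \xi$. If $v \in G$ is not conjugate to an element of $\langle u \rangle$, then $D$ can be chosen so that also $D(v) \in (1-v)\cE(G)$.
\item Every cocycle $G \to \ell^2(G,\RR)$ is a pointwise limit of tame cocycles.
\end{enumerate}
\end{proposition}
\begin{proof}
If $D(v) = (1-v)\eta$, then $D(v^k) = (1-v^k)\eta$ for all $k$. So we may assume that $v$ is indivisible. Fix a hierarchical presentation and words representing $u$ and $v$, and consider the matrix
\begin{gather*}
M = \begin{pmatrix} J & 0 \\ \partial u & 0 \\ \partial v & v - 1 \end{pmatrix}
\end{gather*}
over $\ZZ G$. If no $v$ is given, omit the last row and column.

We claim that $MM^*$ is invertible over $\Cr(G)$. Otherwise some state vanishes on $MM^*$. Its GNS representation gives a tempered $\pi$ and a non-zero row $(\xi_R,\xi_u,\xi_v)$ over $\pi$ with
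\begin{gather*}
\xi_RJ + \xi_u\,\partial u + \xi_v\,\partial v = 0, \qquad \xi_v(v-1) = 0.
\end{gather*}
Applying the last differential of \eqref{eq:complex} to the first equation gives $\xi_u(u-1) = 0$. That equation thus says that $\Phi$ annihilates $(\xi_u,\xi_v) \in \rH_1(\langle u \rangle,\pi) \oplus \rH_1(\langle v \rangle,\pi)$. Proposition \ref{prop:homology} yields $\xi_u = \xi_v = 0$, and then $\xi_R \in \rH_2(G,\pi) = 0$. This contradiction proves the claim.

For small $\lambda > 0$ we have $\|1 - \lambda MM^*\| < 1$ and $(MM^*)^{-1} = \lambda\sum_j (1 - \lambda MM^*)^j$. So the right inverse $M^*(MM^*)^{-1}$ of $M$ is approximated in norm, with error exponentially small in $l$, by real matrices supported in the ball of radius $l$. A real vector lies in $\cE(G)$ exactly if it has such approximations in $\ell^2$. Hence this right inverse preserves columns over $\cE(G)$. We can therefore solve $M(\zeta,\eta)^{\mathrm t} = (0,\xi,0)^{\mathrm t}$ over $\cE(G)$. The column $\zeta$ defines the cocycle required in (i).

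The corner $JJ^*$ of $MM^*$ is invertible too. By the same reasoning, the orthogonal projection $1 - J^*(JJ^*)^{-1}J$ onto $\ker J$ preserves the dense subspace $\cE(G)^X$ of $\ell^2(G,\RR)^X$. This proves (ii).
\end{proof}

We also need cocycles that are small on the generators and close to $\delta_1$ on a long word. For free groups of rank at least three they were found in \cite[Section 4]{OAI}; see also \cite[Section 3.1]{Sh2}.

\begin{proposition}
\label{prop:small}
Let $G \in \cH$ be non-cyclic with finite generating set $X$, and let $\eps > 0$. There are a tame cocycle $D$ and an element $w \in G \cap \SU(\Cr(G))$ such that $\|D(x)\|_2 < \eps$ for all $x \in X$ and $\|D(w) - \delta_1\|_2 < \eps$.
\end{proposition}
\begin{proof}
Let $\cU$ be the algebra of operators affiliated with $\mathrm{L}(G)$. For $g \neq 1$, the element $1 - g$ is invertible in $\cU$. By the observation after Lemma \ref{lem:steps}, one of the groups in the construction of $G$ is a free group $\FF(a,b)$. Define a cocycle $Z: \FF(a,b) \to \cU$ by $Z(a) = 1$ and $Z(b) = 0$. It extends through each subsequent step. In a free product, extend by zero. In an amalgam over $\langle z \rangle$, extend to the other factor by $g \mapsto (1-g)(1-z)^{-1}Z(z)$. In an HNN extension, put $Z(t) = (1-v)^{-1}(Z(v) - tZ(u))$. So $Z$ extends to $G$.

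Put $w_0 = 1$ and $w_m = [a,b][a,b^2] \dotsm [a,b^m]$. These elements lie in $\SU(\Cr(G))$ by Lemma \ref{lem:su}. Since $Z([a,b^j]) = 1 - [a,b^j]b^j$, we have $Z(w_m) = T_m(1)$, where
\begin{gather*}
T_m(\lambda) = \sum_{j=0}^{m-1} w_j - \sum_{j=1}^m \lambda^jw_jb^j \qquad (\lambda \in \CC).
\end{gather*}
Write $T_m = T_m(1)$, and let $\det$ be the Fuglede--Kadison determinant. For $|\lambda| = 1$, the automorphism $a \mapsto a$, $b \mapsto \lambda b$ of $\Cr(\FF(a,b))$ takes $T_m$ to $T_m(\lambda)$. As $\log\det$ of a holomorphic operator function is subharmonic \cite{LBrown}, it follows that $\det T_m \geq \det T_m(0)$. The commutators $[a,b^j]$ form a free family, and hence so do $w_1, \dotsc, w_{m-1}$. For $m \geq 3$, the squared determinant of the sum of $1$ and $m-1$ free generators is $(m-1)^{m-1}/m^{m-2}$ \cite{BA}. Thus $(\det T_m)^2 \geq m/e$.

In particular $T_m$ is invertible in $\cU$. The $2m$ group elements occurring in $T_m$ are distinct, so $Y = T_m^*T_m/m$ satisfies $\tau(Y) = 2$ and $\tau(Y - \log Y) \leq 3$. Since $t - \log t \geq \max(0,-\log t)$ for $t > 0$, we obtain
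\begin{gather*}
\tau\bigl(1_{[0,K]}(|T_m|)\bigr) \leq \frac{3}{\log(m/K^2)} \qquad (0 < K^2 < m).
\end{gather*}
Hence $T_m^{-1} \to 0$ in measure, and so $Z(x)T_m^{-1} \to 0$ in measure for $x \in X$. For large $m$ there is thus a projection $q \in \mathrm{L}(G)$ with $\|1 - q\|_2 < \eps$ and $\|Z(x)T_m^{-1}q\| < \eps$ for all $x \in X$. The cocycle $g \mapsto Z(g)T_m^{-1}q$ takes values in $\mathrm{L}(G) \subset \ell^2(G)$ and equals $q$ at $w = w_m$. So it satisfies the required inequalities. They persist when we take real parts of the coefficients and then approximate by a tame cocycle, using Proposition \ref{prop:prescribed}(ii).
\end{proof}

\section{An acyclic free factor is absorbed}
\label{sec:absorption}

In this section we introduce the auxiliary group $P$ and show that a free product with it does not change $\Cr(G)$. It is the fundamental group of the simplest infinite grope, a space familiar from geometric topology \cite{Can}.

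\begin{notation}
Let $P$ be the group with generators $p_\sigma$, indexed by the finite binary strings, and relations $p_\sigma = [p_{\sigma 0},p_{\sigma 1}]$. Write $p$ for the generator indexed by the empty string. The $p_\sigma$ with $|\sigma| = k$ freely generate a subgroup $P_k$, and $P$ is the increasing union of the $P_k$.
\end{notation}

Sorting the non-empty strings by their first digit shows that $P \cong P * P$. Since $P_k \subset [P_{k+1},P_{k+1}]$, Lemma \ref{lem:su} gives $P \subset \SU(\Cr(P))$. For the same reason, continuity of K-theory gives $\rK_0(P) = \ZZ[1]$ and $\rK_1(P) = 0$. By \eqref{eq:six-term}, the inclusion $\Gamma \subset \Gamma * P$ thus induces an isomorphism in K-theory for every countable group $\Gamma$.

\begin{lemma}
\label{lem:grope}
Let $y \in \SU(B)$ and let $\sigma$ be a string of length $k$. There is an automorphism of $\Cr(P) * B$ that maps $p_\sigma$ to $p_\sigma y$, and fixes all elements of $B$ and the other generators of $P_k$.
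\end{lemma}
\begin{proof}
Define a cocycle $D$ on $P_k$ by $D(p_\sigma^{-1}) = \delta_1$ and by zero on the other generators. Suppose that it has been extended to a tame cocycle on $P_l$. For each string $\omega$ of length $l$, the commutator $p_\omega$ is indivisible in the free group $P_{l+1}$. Proposition \ref{prop:prescribed} gives a tame cocycle $D_\omega$ on $P_{l+1}$ with $D_\omega(p_\omega) = D(p_\omega)$. Setting $D(p_{\omega j}) = D_\omega(p_{\omega j})$ for $j = 0,1$ extends $D$ to a tame cocycle on $P_{l+1}$. We obtain a tame cocycle on $P$, and apply Corollary \ref{cor:moving}(ii) to it and to $y^{-1}$.
\end{proof}

\begin{theorem}
\label{thm:absorption}
If $G \in \cH$ is not cyclic, then $\Cr(G) \cong \Cr(G * P)$.
\end{theorem}
\begin{proof}
Put $A = \Cr(G)$ and $\tilde A = \Cr(G * P)$. We claim that for finite sets $\mathcal{F} \subset A$, $\mathcal{G} \subset \tilde A$ and $\eps > 0$ there is an automorphism $\Theta$ of $\tilde A$ with
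\begin{equation}
\label{eq:approx}
\|\Theta(x) - x\| < \eps \quad (x \in \mathcal{F}), \qquad \operatorname{dist}(z,\Theta(A)) < \eps \quad (z \in \mathcal{G}).
\end{equation}
By polynomial approximation, it suffices to treat the case where $\mathcal{F} = X$ generates $G$ and $\mathcal{G}$ consists of $X$ and the generators $y_1, \dotsc, y_N$ of some $P_k$.

We choose elements $w_j \in G$ and automorphisms $\theta_j$ of $\tilde A$ successively for $j = 1, \dotsc, N$. Apply Proposition \ref{prop:small} with a sufficiently small tolerance, and then Corollary \ref{cor:moving} with $B = \Cr(P)$ and $y = y_j$. This gives $w_j \in G \cap \SU(A)$ and an automorphism $\alpha$ fixing $P$ pointwise. It moves each element of $X \cup \{w_1, \dotsc, w_{j-1}\}$ by less than $\eps/N$, and $\|\alpha(w_j) - y_jw_j\| < \eps/N$. By Lemma \ref{lem:grope} there is an automorphism $\beta$ with $\beta(y_j) = y_jw_j^{-1}$ that fixes the other $y_i$ and all elements of $A$. Then $\theta_j = \beta\alpha$ fixes $y_i$ for $i \neq j$, moves each element of $X \cup \{w_1, \dotsc, w_{j-1}\}$ by less than $\eps/N$, and satisfies $\|\theta_j(w_j) - y_j\| < \eps/N$. The product $\Theta = \theta_1 \dotsm \theta_N$ moves each element of $X$ by less than $\eps$, and
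\begin{gather*}
\|\Theta(w_j) - y_j\| = \|\theta_j \dotsm \theta_N(w_j) - y_j\| < \eps.
\end{gather*}
This proves the claim.

We finish with the usual approximate intertwining. Choose dense sequences $(a_n)$ in $A$ and $(z_n)$ in $\tilde A$. We construct automorphisms $\Psi_n = \Theta_1 \dotsm \Theta_n$ of $\tilde A$ and elements $a_{n,j} \in A$, $j \leq n$, with $\|\Psi_n(a_{n,j}) - z_j\| < 2^{-n}$. To obtain $\Theta_n$, apply \eqref{eq:approx} with $\eps = 2^{-n}$, with $\mathcal{G} = \Psi_{n-1}^{-1}\{z_1, \dotsc, z_n\}$, and with $\mathcal{F}$ consisting of $a_1, \dotsc, a_n$ and all $a_{l,j}$ for $l < n$. Then $\Psi_n|_A$ converges pointwise to an isometric, trace preserving *-homomorphism $\Psi: A \to \tilde A$. Since $\|\Psi(a_{n,j}) - z_j\| < 2^{1-n}$, it is surjective.
\end{proof}

\section{Computing K-theory through model groups}
\label{sec:models}

In this section we replace the relators of a group in $\cH$, one at a time, by relations involving copies of $P$. We then read off the K-theory from the resulting model.

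\begin{notation}
For a group $\Gamma$ and any $r \in \Gamma$, possibly trivial, take two copies $(P',p')$ and $(P'',p'')$ of $(P,p)$ and put
\begin{gather*}
\Gamma\{r\} = \langle \Gamma * P' * P'' \mid r = p'^{-1}p'' \rangle = (\Gamma * P') *_{p'r = p''} P''.
\end{gather*}
For a finite family $R$ in $\Gamma$, define $\Gamma\{R\}$ by iterating this construction with new copies of $P$ for each member. The order does not matter.
\end{notation}

The group $\Gamma$ embeds in $\Gamma\{R\}$, and $r \equiv 1$ in $\Cr(\Gamma\{R\})$ for all $r \in R$. Also $(\Gamma * \Lambda)\{R\} = \Gamma\{R\} * \Lambda$ for every group $\Lambda$. The next lemma is the reason for the construction.

\begin{lemma}
\label{lem:invariance}
An isomorphism $\theta: \Cr(\Gamma) \to \Cr(\Gamma')$ with $\theta(r) \equiv r'$, where $r \in \Gamma$ and $r' \in \Gamma'$, extends to an isomorphism $\Cr(\Gamma\{r\}) \to \Cr(\Gamma'\{r'\})$.
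\end{lemma}
\begin{proof}
By Lemma \ref{lem:grope}, there is an automorphism of $\Cr(\Gamma' * P')$ that fixes $\Gamma'$ pointwise and maps $p'$ to $p'r'\theta(r)^{-1}$. Its composition with $\theta * \mathrm{id}$ maps $p'r$ to $p'r'$. Now apply Lemma \ref{lem:gluing}(i).
\end{proof}

\begin{theorem}
\label{thm:model}
Let $\langle X \mid R \rangle$ be a hierarchical presentation of $G \in \cH$. There is an isomorphism
\begin{gather*}
\theta: \Cr(G * P) \to \Cr(\FF(X)\{R\} * P)
\end{gather*}
such that $\theta(x) \equiv x$ for all $x \in X$.
\end{theorem}
\begin{proof}
For groups $\Gamma,\Gamma'$ equipped with maps from one set $X$, write $\Gamma \approx \Gamma'$ if there is an isomorphism $\theta: \Cr(\Gamma * P) \to \Cr(\Gamma' * P)$ with $\theta(x) \equiv x$ for $x \in X$. This is an equivalence relation. Since $P \cong P * P$, it is compatible with free products, and $\Gamma \approx \Gamma * P$. Such a $\theta$ satisfies $\theta(r) \equiv r$ for every word $r$ in $X$. So by Lemma \ref{lem:invariance}, $\Gamma \approx \Gamma'$ implies $\Gamma\{r\} \approx \Gamma'\{r\}$.

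We prove $G \approx \FF(X)\{R\}$ by induction along Lemma \ref{lem:steps}. The initial groups and steps of type (a) are immediate. In case (b) put $\Lambda = H * K$ and $r = vu^{-1}$. In case (c) put $\Lambda = H * \langle t \rangle$ and $r = t^{-1}vtu^{-1}$. By induction $\Lambda \approx \FF(X)\{R \setminus r\}$, and therefore $\Lambda\{r\} \approx \FF(X)\{R\}$. It remains to show that $G \approx \Lambda\{r\}$.

By Proposition \ref{prop:prescribed}, there is a tame cocycle on $H$ with $D(u) = \delta_1$ and, in case (c), with $D(v) \in (1-v)\cE(H)$. Apply Corollary \ref{cor:moving} with $B = \Cr(P' * P'')$ and $y = p'^{-1}p''$. Writing $\tilde H = H * P' * P''$, we obtain an automorphism $\alpha$ of $\Cr(\tilde H)$ with $\alpha(u) = yu$ and $\alpha(g) \equiv g$ for $g \in H$. In case (c) it also satisfies $\alpha(v) = WvW^*$ with $W \equiv 1$. By Lemma \ref{lem:gluing}, $\alpha$ extends to an isomorphism from $\Cr(G * P' * P'')$ onto the reduced \Cstar-algebra of
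\begin{gather*}
\tilde H *_{yu = v} K, \qquad \text{respectively} \qquad \langle \tilde H,t \mid t(yu)t^{-1} = v \rangle.
\end{gather*}
In both cases the new relation reads $r = y$, so this group is $\Lambda\{r\}$. The extension fixes $K$, respectively maps $t$ to $Wt \equiv t$. Hence $G \approx G * P' * P'' \approx \Lambda\{r\}$.
\end{proof}

The following formulas can also be derived from Pimsner's sequences \cite{Pim} applied directly to $G$.

\begin{corollary}
\label{cor:k-theory}
Let $G \in \cH$.
\begin{itemize}
\item The map $g \mapsto [g]$ induces an isomorphism $\rH_1(G,\ZZ) \cong \rK_1(\Cr(G))$.
\item $\rK_0(\Cr(G)) \cong \ZZ[1] \oplus \rH_2(G,\ZZ)$.
\end{itemize}
\end{corollary}
\begin{proof}
Apply \eqref{eq:six-term} to $\Gamma\{r\} = (\Gamma * P') *_\ZZ P''$. The map $\rK_0(\ZZ) \to \rK_0(P'')$ is an isomorphism, $\rK_1(P'') = 0$, and $[p'r] = [r]$ in $\rK_1(\Gamma * P') = \rK_1(\Gamma)$. This gives an exact sequence
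\begin{gather*}
0 \to \rK_0(\Gamma) \to \rK_0(\Gamma\{r\}) \to \ZZ \xrightarrow{\ 1 \mapsto [r]\ } \rK_1(\Gamma) \to \rK_1(\Gamma\{r\}) \to 0.
\end{gather*}
Start from $\FF(X)$ and add the members of $R$ one at a time. We find that $\rK_1(\FF(X)\{R\})$ is the cokernel of $\ZZ^R \to \ZZ^X$. The group $\rK_0$ gains a direct summand $\ZZ$ whenever the class of the new relator is torsion modulo the previous ones, and is unchanged otherwise. The number of these steps is the rank of the kernel of $\ZZ^R \to \ZZ^X$. Theorem \ref{thm:model} transfers the result, together with the classes $[x]$, to $G$.
\end{proof}

\section{Classification of the group \Cstar-algebras by K-theory}
\label{sec:classification}

In this section we bring the models into normal form and deduce the main theorems.

\begin{theorem}
\label{thm:classification}
For $G,G' \in \cH$ the following statements are equivalent.
\begin{enumerate}
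\item There is a trace preserving isomorphism $\Cr(G) \cong \Cr(G')$.
\item $\Cr(G)$ and $\Cr(G')$ are isomorphic \Cstar-algebras.
\item $\rK_i(\Cr(G)) \cong \rK_i(\Cr(G'))$ for $i = 0,1$.
\item $\rH_i(G,\ZZ) \cong \rH_i(G',\ZZ)$ for $i = 1,2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (i) implies (ii), which implies (iii). Corollary \ref{cor:k-theory} shows that (iii) implies (iv), since $\rH_2$ is free abelian of finite rank. Assume (iv). Then $n(G) = n(G')$. If this number is at most $1$, the two groups are isomorphic cyclic groups. Otherwise both are non-cyclic. By Theorems \ref{thm:absorption} and \ref{thm:model}, it then suffices to prove the following. For $F = \FF(x_1, \dotsc, x_k)$ and $R = (r_1, \dotsc, r_m)$, the algebra $\Cr(F\{R\} * P)$ with its trace depends only on the kernel and the cokernel of $\ZZ^m \to \ZZ^k$.

The isomorphism class of the group $F\{R\}$ does not change if we apply an automorphism of $F$ to $R$ or permute $R$. It also does not change if we invert one $r_j$, which amounts to exchanging $P'$ and $P''$. Moreover, $\Cr(F\{R\})$ does not change if we multiply one $r_j$ by an element of $[F,F]$ or by $r_i^{\pm 1}$ with $i \neq j$. Indeed, these elements lie in $\SU(\Cr(F\{R \setminus r_j\}))$, so Lemma \ref{lem:invariance} applies with $\theta = \mathrm{id}$.

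These moves realise all invertible integer row and column operations on the relation matrix, and they allow us to change each relator within its homology class. By the Smith normal form, we may assume that $r_j = x_j^{d_j}$ for $j \leq l$, with positive integers $d_1 \mid \dots \mid d_l$, and that $r_j = 1$ for $j > l$. Then $F\{R\} * P$ is the free product of $P$, of $\FF_{k-l}$, of the groups $\langle x \rangle\{x^{d_j}\}$ for $j \leq l$, and of $m - l$ copies of $P' *_{p' = p''} P''$. A factor with $d_j = 1$ is isomorphic to $P * P$ and can be merged with $P$. What remains depends only on $k - l$, on $m - l$ and on the $d_j > 1$. These numbers are determined by the kernel and the cokernel.
\end{proof}

To produce examples, we use the combination theorem of Bestvina and Feighn \cite{BF} in the following form; see also \cite{Kap}. A finite graph of hyperbolic groups with cyclic edge groups has hyperbolic fundamental group if the paths in the Bass--Serre tree with non-trivial pointwise stabiliser have bounded length.

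\begin{theorem}
\label{thm:range}
The pairs $(\rK_0(\Cr(G)),\rK_1(\Cr(G)))$ for non-cyclic $G \in \cH$ are exactly the pairs $(\ZZ^{1+h},\ZZ^{n+h} \oplus T)$ with $h \geq 0$, $n \geq 2$ and $T$ finite abelian. For every non-cyclic $G \in \cH$ and every $N$, there is a group $G_N \in \cH$ that needs at least $N$ generators and satisfies $\Cr(G_N) \cong \Cr(G)$.
\end{theorem}
\begin{proof}
The K-groups have the stated form by Corollary \ref{cor:k-theory} and the inequality $n(G) \geq 2$. Conversely, fix $h$, $n$ and $T = \bigoplus_{i=1}^l \ZZ/d_i\ZZ$, and choose distinct primes $k_1, \dotsc, k_N$. Let $a,b$ be two of the free generators of $\FF_n$, and put $u_j = [a,b^j]$. Define $G_N$ by adjoining to $\FF_n$ generators $t_i$, $z_i$, $c_j$ with the relations
\begin{gather*}
t_iu_{2i-1}t_i^{-1} = u_{2i} \quad (i \leq h), \qquad z_i^{d_i} = u_{2h+i} \quad (i \leq l), \qquad c_j^{k_j} = ab^j \quad (j \leq N).
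\end{gather*}
This is a graph of free groups with cyclic edge groups in which every edge meets the vertex $\FF_n$. The words $u_j$ and $ab^j$, $j \geq 1$, generate pairwise non-conjugate maximal cyclic subgroups of $\FF_n$. So no non-trivial element fixes two edges of the Bass--Serre tree that meet at a vertex of type $\FF_n$. Hence none fixes a path of length three, and $G_N \in \cH$.

The abelianised relators are $h$ zero vectors, the vectors $d_iz_i$, and the vectors $k_jc_j - a - jb$. The last $N$ are linearly independent modulo every prime, so they span a direct summand of rank $N$. Therefore $\rH_2(G_N,\ZZ) \cong \ZZ^h$ and $\rH_1(G_N,\ZZ) \cong \ZZ^{n+h} \oplus T$. Killing all generators except the $c_j$ maps $G_N$ onto $\ZZ/k_1\ZZ * \dots * \ZZ/k_N\ZZ$, which needs $N$ generators by Grushko's theorem. Corollary \ref{cor:k-theory} and Theorem \ref{thm:classification} finish the proof.
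\end{proof}

\begin{example}
The group $G = \langle a,b,c \mid a^2b^2c^3 \rangle$ is the amalgam $\FF(a,b) *_{a^2b^2 = c^{-3}} \langle c \rangle$. It lies in $\cH$ by the combination theorem, because $a^2b^2$ is indivisible in $\FF(a,b)$. The vector $(2,2,3)$ is primitive, so $\rH_1(G,\ZZ) \cong \ZZ^2$ and $\rH_2(G,\ZZ) = 0$. Hence
\begin{gather*}
\Cr(G * \FF_{n-2}) \cong \Cr(\FF_n) \qquad (n \geq 2).
\end{gather*}
The groups are not isomorphic. Indeed, $G$ maps onto $\ZZ/2\ZZ * \ZZ/2\ZZ * \ZZ/3\ZZ$, so $G * \FF_{n-2}$ needs $n+1$ generators.
\end{example}

\begin{example}
For $g \geq 3$, both $\pi_1\Sigma_g$ and $\pi_1\Sigma_2 * \FF_{2g-4}$ have $\rH_1 \cong \ZZ^{2g}$ and $\rH_2 \cong \ZZ$. So $\Cr(\pi_1\Sigma_g)$ is the reduced free product of $\Cr(\pi_1\Sigma_2)$ and $\Cr(\FF_{2g-4})$, although $\pi_1\Sigma_g$ is one-ended. On the other hand, $\rK_0$ distinguishes it from every $\Cr(\FF_n)$, in contrast to the von Neumann algebraic result of \cite{Sh1}.
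\end{example}

\begin{remark}
Our argument does not cover all groups with a cyclic hierarchy. For $\ZZ^2$ the trivial representation is tempered and has non-zero second homology, so Proposition \ref{prop:homology} fails. The groups $\ZZ^2 * \FF_2$ and $\pi_1\Sigma_2$ have the same homology, and the method leaves open whether their reduced \Cstar-algebras are isomorphic.
\end{remark}

\end{document}
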